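# A Calabi–Yau theorem for pluriclosed manifolds with maximal torus action

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a compact complex manifold with a maximal torus action, we determine which Aeppli classes contain an invariant steady pluriclosed soliton, and which contain an invariant Bismut–Hermitian–Einstein metric. Each criterion asks for a positive solution of a finite linear system. As an application, compact simply connected Bismut–Hermitian–Einstein threefolds have infinitely many diffeomorphism types. This answers a question of Streets.

## 1. Introduction

A Hermitian metric $\omega$ is *pluriclosed* if $\partial\bar\partial\omega=0$. Let $\rho$ be the Ricci form of its Bismut connection. A pluriclosed metric is *Bismut–Hermitian–Einstein* (BHE) if $\rho=0$. It is a *steady soliton* if $\rho^{1,1}=L_X\omega$ for a real holomorphic vector field $X$. BHE metrics are non-Kähler counterparts of Calabi–Yau metrics, but $c_1=0$ does not guarantee their existence [GJS].

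Write
$$M_r=\#^{r}(S^2\times S^4)\,\#^{r+1}(S^3\times S^3),\qquad Y_r=\#^r(S^2\times S^3).$$

**Previous results.** Compact non-Kähler BHE surfaces are finite quotients of standard Hopf surfaces [GI]. Solitons on diagonal Hopf surfaces were constructed in [S1, SU]. Until 2026, all known compact BHE manifolds were covered by products of Lie groups and Ricci-flat Kähler manifolds.

- Apostolov, Lahdili and Lee [ALL], building on supergravity solutions of Couzens, Gauntlett, Martelli and Sparks, found further examples on $M_0$ and $S^1\times Y_1$. They also found Futaki-type obstructions.
- With Rochon [ALLR], they obtained examples on $M_3$, $M_5$ and $S^1\times Y_9$ by gluing.
- Streets [S2] showed that, under hypotheses on its orbifold quotient, a quasi-regular non-Kähler BHE threefold is finitely covered by $S^3\times T^3$, some $M_r$, or some $S^1\times Y_r$. In analogy with Yau's finiteness conjecture, he asked whether BHE manifolds with free abelian fundamental group have finitely many diffeomorphism types in a given dimension [S2, Remark 1.5(4)].

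**New results.**

**Theorem 1.** *Every $M_r$ with $r\ge1$, and every $S^1\times Y_r$ with $r\geq2$, carries a non-Kähler BHE structure. So does the moment-angle manifold of a $(2N-2)$-gon, a 2-connected manifold of complex dimension $N$, for every $N\ge4$.*

Thus every manifold in Streets's list carries a BHE structure. We do not claim that our examples are quasi-regular.

Theorem 1 follows from a general criterion. An effective action of a compact torus $G$ on a connected manifold $M$ is *maximal* if $\dim G+\dim G_p=\dim_{\mathbb R}M$ for some $p$. Let $M$ be a compact complex manifold, not a torus, with a maximal action by biholomorphisms. It has an associated complete fan with ray generators $\nu_1,\dots,\nu_d$. In §2 we attach a symmetric $d\times d$ matrix $q$ to the Aeppli class of any $G$-invariant pluriclosed metric $\omega$.

**Theorem 2.** *The Aeppli class of $\omega$ contains a $G$-invariant steady soliton if and only if there are numbers $c_j$ with*
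$$c_j>0,\qquad \sum_j q_{ij}c_j=1\quad(i=1,\dots,d).\tag{S}$$
*It contains a $G$-invariant BHE metric if and only if* (S) *has a solution with $\sum_jc_j\nu_j=0$.*

**Method.** The starting idea is Ishida's [I2]. He works transversally to the canonical foliation of the torus action, and uses convexity of a moment map to relate a transverse Kähler form to the fan. The transverse part of a pluriclosed metric need not be closed. We show that it still has a moment map, now with values in a pseudo-Euclidean space. The image is a spacelike submanifold of a convex polyhedron with null facets.

Pluriclosed flow then becomes spacelike mean curvature flow (see [LL] for that flow), and the facet functions supply the a priori estimates. The boundary conditions are modelled on the toric Kähler theory of Guillemin and Abreu. Theorem 2 is an analogue of the Wang–Zhu theorem [WZ], and flowing to the soliton on Hopf surfaces appears in [SU].

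## 2. The moment map

### Coordinates

We use Ishida's classification [I1], recalled in [I2, §5]. The manifold $M$ is the quotient of a smooth toric variety $X(\Delta)$ by a free proper action of a complex vector group. It has an open dense orbit
$$M^\circ=(\mathbb C^n\times\mathbb C^\ell)/\Lambda$$
with coordinates $(\zeta,w)$. Here $\mathfrak g=\{\operatorname{Re}\zeta=0\}$, and $\Lambda$ is a lattice in $\mathfrak g$. The canonical foliation is $d\zeta=0$. The map $x=\zeta+\bar\zeta$ identifies $M^\circ/G$ with $V=\mathbb R^n$.

The complement of $M^\circ$ is a union of divisors $D_1,\dots,D_d$. The circle fixing $D_i$ has generator
$$\lambda_i=2\pi\mathrm i\,(-\nu_i,p_i)\in\Lambda,\qquad \nu_i\in V,\quad p_i\in\mathbb C^\ell .$$
The $\nu_i$ generate a complete simplicial fan, and the $\lambda_i$ of each cone are part of a basis of $\Lambda$. Conversely, all such data define such a manifold. We identify cones with their index sets.

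Let $\sigma$ be a maximal cone, and let $B_\sigma$ be the linear map with $B_\sigma\nu_i=p_i$ for $i\in\sigma$. Put
$$\zeta=\sum_{i\in\sigma}\zeta_\sigma^i\nu_i,\quad x=\sum_{i\in\sigma}y_i\nu_i,\quad w_\sigma=w+B_\sigma\zeta,\quad z_i=e^{-\zeta^i_\sigma},\quad s_i=|z_i|^2=e^{-y_i}.$$
Then $(z,w_\sigma)$ give local coordinates on $M_\sigma=M\setminus\bigcup_{j\notin\sigma}D_j$. The compact sets $\{s\le1\}\subset M_\sigma$ cover $M$. The charts $s$ make $M/G$ a contractible manifold with corners.

We call $(\zeta_\sigma,w_\sigma)$ the *$\sigma$-coordinates*. Latin indices refer to $\zeta$, Greek indices to $w$, and capitals to both. On invariant functions, $\partial/\partial\zeta^j$ and $\partial/\partial\bar\zeta^j$ both act as $\partial_j=\partial/\partial x^j$, while $\partial_\alpha=0$.

An invariant real $(1,1)$-form with coefficients $\mathrm ig_{A\bar B}$ in $\sigma$-coordinates is smooth on $M_\sigma$ exactly when:

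- all coefficients are smooth in $s$;
- $g_{j\bar j}$ and $g_{j\bar\alpha}$ are divisible by $s_j$;
- $g_{j\bar k}$ is divisible by $s_js_k$ for $j\ne k$.

Similarly, an invariant $(1,0)$-form $\psi$ is smooth when its coefficients are smooth in $s$ and $s_j$ divides $\psi_j$. We write $\mathcal D\psi=-\mathrm i\bar\partial\psi+\mathrm i\partial\bar\psi$. The Aeppli class of $\omega$ consists of the forms $\omega+\mathcal D\psi$.

### Construction

Give $E=V\oplus V^*\oplus\mathbb C^\ell$ the real quadratic form
$$\langle(x,u,f),(x,u,f)\rangle=u(x)-|f|^2 .$$
It has signature $(n,n+2\ell)$, and vectors with $x=0$ have nonpositive square.

**Lemma 3.** *Let $\omega$ be an invariant pluriclosed metric. Then $g_{\alpha\bar\beta}$ is constant; choose $w$ so that it is the identity. There is a map $F=(x,u,f):V\to E$, called a moment map, such that*
$$g_{j\bar\alpha}=\partial_jf^\alpha,\qquad 2\operatorname{Re}g_{j\bar k}=\partial_ju_k+\partial_ku_j.\tag{1}$$
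*With $\vartheta=dw+\partial f$ we have*
$$\omega=\mathrm ih_{j\bar k}\,d\zeta^j\wedge d\bar\zeta^k+\mathrm i\sum_\alpha\vartheta^\alpha\wedge\bar\vartheta^\alpha,\qquad \operatorname{Re}h_{j\bar k}=\langle\partial_jF,\partial_kF\rangle,\tag{2}$$
*and $\operatorname{Im}h$ is a closed 2-form on $V$. For every moment map there are vectors $e_i=(\nu_i,b_i,p_i)$ and constants $a_i$ such that:*

(a) *$\langle e_i,e_j\rangle=0$ whenever $i,j$ lie in a common cone, including $i=j$;*

(b) *$F-\sum_{i\in\sigma}y_ie_i$ is smooth on $M_\sigma$;*

(c) *$\mu_i:=a_i-2\langle F,e_i\rangle$ vanishes on $D_i$.*

*Along $D_i$ one has $\mu_i/s_i=h_{i\bar i}/s_i>0$ in $\sigma$-coordinates.*

*Proof.* First work in $\sigma$-coordinates. Let $u_j=-\int_{y_j}^\infty g_{j\bar j}\,dy_j$. This function is smooth in $s$ and divisible by $s_j$. The equation $\partial\bar\partial\omega=0$ implies that
$$\partial_jg_{C\bar D}-\partial_Dg_{C\bar j}-\partial_Cg_{j\bar D}+\partial_C\partial_Du_j$$
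is independent of $y_j$. It is divisible by $s_j$, so it vanishes. We use this for four choices of $(C,D)$.

- The choice $(\alpha,\beta)$ shows that $g_{\alpha\bar\beta}$ is constant.
- The choice $(k,\alpha)$ shows that $g_{j\bar\alpha}dy_j$ is closed. This form is smooth in $s$, so it has a primitive $f^\alpha$ smooth in $s$.
- The choice $(k,k)$ shows that $2\operatorname{Re}g_{j\bar k}-\partial_ju_k-\partial_ku_j$ is independent of $y_k$. Being divisible by $s_k$, it is zero.
- The imaginary part for $(k,l)$ shows that $\operatorname{Im}g_{j\bar k}$ is closed. Hence so is $\operatorname{Im}h$, because $h_{j\bar k}=g_{j\bar k}-\partial_jf\cdot\partial_k\bar f$.

All the assertions now hold in this chart, with $e_i=(\nu_i,0,0)$ and $\mu_i=-u_i$.

Replacing $w$ by $w+B\zeta$ transforms solutions of (1) by the isometry
$$(x,u,f)\mapsto(x,\;u-2B^tf+B^tBx,\;f-Bx),$$
where $B^t$ is the real transpose. In fixed coordinates, (1) determines $F$ up to constants and the isometries $u\mapsto u+Kx$ with $K$ skew. So the assertions hold on every $M_\sigma$ for any moment map. Finally, $e_i=\lim_{r\to\infty}F(r\nu_i)/r$ and $a_i=2\langle F,e_i\rangle|_{D_i}$ do not depend on $\sigma$. ∎

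Define
$$q_{ij}=-2\langle e_i,e_j\rangle .$$
This depends only on the Aeppli class. Indeed, if two invariant metrics differ by $\mathcal D\psi$, we may average $\psi$ over $G$. Their moment maps can then be chosen to differ by the bounded map $(0,2\operatorname{Re}\psi_j,\bar\psi_\alpha)$.

Conversely, for any smooth $F=(x,u,f)$, let $\omega_F$ be the form (2) with the *real* matrix $h_{jk}=\langle\partial_jF,\partial_kF\rangle$. Differentiating its coefficients shows that a variation $\dot F=(0,\dot u,\dot f)$ changes $\omega_F$ by $\mathcal D\,\Gamma(\dot F)$, where
$$\Gamma(\dot F)=\langle\dot F,\partial_jF\rangle d\zeta^j+\bar{\dot f}\cdot\vartheta
=\Big(\tfrac12\dot u_j+\mathrm i\operatorname{Im}(\partial_jf\cdot\bar{\dot f})\Big)d\zeta^j+\bar{\dot f}\cdot dw.\tag{3}$$
Deforming $F$ to $(x,0,0)$ shows that $\partial\bar\partial\omega_F=0$. Call $F$ *admissible* if it satisfies (a)–(c). In that case $\omega_F$ is smooth on $M$, by the divisibility criterion.

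**Lemma 4.** *If $F$ is a moment map of $\omega$, then $\omega_F$ is a metric in the Aeppli class of $\omega$.*

*Proof.* The conjugation $z\mapsto\bar z$ exchanges the transverse metrics $h$ and $\bar h$, so their average is positive on each chart. The closed form $\operatorname{Im}h$ is smooth on the contractible space $M/G$. Hence $\operatorname{Im}h_{j\bar k}=\partial_kv_j-\partial_jv_k$ for a smooth 1-form $v$ on $M/G$, and $\omega-\omega_F=\mathcal D(\mathrm iv_jd\zeta^j)$. ∎

### Convexity

By (b), on $M_\sigma$ we have
$$\mu_i=\sum_{j\in\sigma}q_{ij}y_j+\text{smooth}.\tag{4}$$
The next lemma plays the role of Ishida's normal fan lemma [I2, Lemma 5.3].

**Lemma 5.** *Let $F$ be admissible with $\omega_F>0$.*

1. *We have $h(\nu_i,\nu_i)\le-\partial_{\nu_i}\mu_i$, and hence $h(\nu_i,\nu_i)\le|\nabla\mu_i|_h^2$.*
2. *We have $q_{ij}\ge0$, and $\mu_i$ takes values in $(0,\infty]$ on $M\setminus D_i$.*
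3. *Suppose that $I$ is not a cone and $q_{ij}=0$ for all $i,j\in I$. Then $\sum_{i\in I}\mu_i$ is at least a positive constant depending only on the $e_j$ and $a_j$.*

*Proof.* (1) The vector $\partial_{\nu_i}F-e_i$ has $x=0$, so its square is nonpositive. This is the first inequality. The second follows by Cauchy–Schwarz.

(2) By (1), $\mu_i(x+r\nu_i)$ decreases strictly to $0$ as $r\to\infty$. So $\mu_i>0$ on $V$, and (4) gives $q_{ij}\ge0$.

Suppose $\mu_i$ vanishes at a point $P$ of the open stratum of a cone $\tau\not\ni i$. Then $\mu_i$ is smooth near $P$ and $d\mu_i(P)=0$. By (1), $h(\nu_i,\nu_i)$ vanishes at $P$, which means that $\nu_i=\sum_{j\in\tau}t_j\nu_j$. Some $t_j$ is negative, since $i\notin\tau$. Obtain $P'$ from $P$ by making only this $s_j$ positive. Motion from $P'$ in the direction $-\nu_i$ tends to $P$ in $M/G$ and strictly increases $\mu_i$. Thus $\mu_i(P)>\mu_i(P')\ge0$, a contradiction.

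(3) Let $v=\sum_Ie_i$. Write $x(v)=\sum_{j\in\tau}t_j\nu_j$, with $\tau$ a cone and $t_j>0$, and put $v'=\sum t_je_j$. Both vectors are null, so
$$0\ge\langle v-v',v-v'\rangle=-2\langle v,v'\rangle\ge0 .$$
Hence $v-v'=(0,\eta,0)$ with $\eta(x(v))=0$. Whenever $\tau\cup\{j\}$ is a cone, $\eta(\nu_j)=2\langle v,e_j\rangle\le0$. So the linear function $\eta$ has a local maximum at $x(v)$, and $\eta=0$.

Therefore $\sum_I\mu_i-\sum_\tau t_j\mu_j$ is the constant $\sum_Ia_i-\sum_\tau t_ja_j$. Evaluating on the open stratum of $\tau$ shows that this constant is positive, by (2) and $I\not\subset\tau$. ∎

## 3. The Bismut Ricci form

In holomorphic coordinates put
$$\gamma_A=g^{P\bar Q}\partial_Pg_{A\bar Q}-\tfrac12\partial_A\log\det g .$$
The Bismut connection on the anticanonical bundle has connection form $\gamma-\bar\gamma+\frac12d\log\det g$. Thus
$$\rho=\mathrm i\,d(\gamma-\bar\gamma),\qquad-\rho^{1,1}=\mathcal D\gamma,\qquad\rho^{2,0}=\mathrm i\,\partial\gamma .$$
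We compute $\gamma$ in the coordinates $(\zeta,w)$. It differs from the corresponding smooth form in $(z,w_\sigma)$ by a form with constant coefficients. Hence its components $\gamma_A$ are smooth functions on $M$.

Let $\Box=h^{j\bar k}\partial_j\partial_k$. This is the Chern Laplacian on invariant functions. Substituting (2) gives
$$\gamma=\gamma^T+\overline{\Box f}\cdot\vartheta,\qquad\gamma^T=\Big(h^{j\bar k}\partial_jh_{l\bar k}-\tfrac12\partial_l\log\det h\Big)d\zeta^l.\tag{5}$$
Since $\operatorname{Im}h$ is closed,
$$2\operatorname{Re}\gamma_l^T=h^{j\bar k}(\partial_jh_{l\bar k}+\partial_kh_{j\bar l}-\partial_lh_{j\bar k})=2\langle\Box F,\partial_lF\rangle .$$
Consequently
$$\Box F=(0,2\operatorname{Re}\gamma_j,\bar\gamma_\alpha),\qquad\text{and}\quad\gamma=\Gamma(\Box F)\ \text{ if }\omega=\omega_F.\tag{6}$$
Along $D_i$, circle symmetry makes the $z_i$-direction orthogonal to the others. The last assertion of Lemma 3 therefore gives
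$$\Box\mu_i=1,\qquad|\nabla\mu_i|^2/\mu_i=1\qquad\text{on }D_i,\tag{7}$$
where $|\nabla\varphi|^2=h^{j\bar k}\partial_j\varphi\,\partial_k\varphi$.

**Proof of necessity in Theorem 2.** Suppose $\omega$ is invariant and $\rho^{1,1}=L_X\omega$. After averaging, $X$ commutes with $G^{\mathbb C}$, so it is a translation field on $M^\circ$. Let $\xi=X(x)\in V$, and put $T=\Box F+\partial_\xi F$.

By (1) and (6), the soliton equation implies that the $f$-component of $T$ is constant, and that its $u$-component has zero symmetrized derivative. By (b), $T$ is bounded. Hence $T$ is constant, and (7) gives $-2\langle T,e_i\rangle=1$.

Let $L$ be the Chern Laplacian plus $X$. This elliptic operator kills constants, so there is a smooth positive probability measure $\mathfrak m$ with $L^*\mathfrak m=0$. Let $U_j$ be minus the logarithm of the squared norm of a section defining $D_j$. Then $F-\sum U_je_j$ is smooth on $M$. Integrating $LF=T$ gives
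$$T=\sum c_je_j,\qquad c_j=\int_{M^\circ}LU_j\,d\mathfrak m .$$
The field $X$ is tangent to $D_j$. By Poincaré–Lelong, the distribution $LU_j$ is therefore a smooth function minus a nonzero positive measure on $D_j$. It pairs to zero with $\mathfrak m$, so $c_j>0$. This proves (S), together with $\xi=\sum c_j\nu_j$. For a BHE metric take $X=0$. ∎

## 4. Proof of sufficiency

By Lemma 4 we may start from $\omega_0=\omega_{F_0}$. Pluriclosed flow $\partial_t\omega=-\rho^{1,1}$ has a unique solution on a maximal interval $[0,t_*)$ [ST]. By uniqueness, the solution is $G$-invariant.

**Lemma 6.** *We have $\omega_t=\omega_{F_t}$, where $\partial_tF=\Box F$ and $F_t-F_0$ is smooth on $M\times[0,t_*)$.*

*Proof.* Put $F_t=F_0+\int_0^t(0,2\operatorname{Re}\gamma_j,\bar\gamma_\alpha)\,dt$. This is a moment map of $\omega_t$, and $\partial_tF=\Box F$ by (6). It remains to show that $h$ stays real.

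Let $\mathcal P(h)$ be the coefficient matrix of $\mathcal D\gamma^T$. From (5),
$$\partial_th_{j\bar k}=\mathcal P(h)_{j\bar k}+2\operatorname{Re}(\partial_j\partial_kf\cdot\overline{\Box f}).$$
So $\eta=h-\bar h$ satisfies $\partial_t\eta=\mathcal P(h)-\mathcal P(\bar h)$. In the coordinates $z$, the second-order part of $\mathcal P(h)_{j\bar k}$ is
$$h^{l\bar m}(\partial_l\partial_{\bar k}h_{j\bar m}+\partial_j\partial_{\bar m}h_{l\bar k}-\partial_j\partial_{\bar k}h_{l\bar m}).$$
Now $\eta$ represents the smooth $\partial\bar\partial$-closed form $2(\omega-\omega_F)$. Therefore
$$\partial_t\eta=h^{l\bar m}\partial_l\partial_{\bar m}\eta+O(|\eta|+|\nabla\eta|)$$
on $M\times[0,t_1]$, for each $t_1<t_*$. The maximum principle for $|\eta|^2$ gives $\eta=0$. ∎

The $e_i$ are constant in time, and $\dot a_i=-1$ by (7). Assume (S), and put
$$T=\sum c_je_j,\qquad\xi=\sum c_j\nu_j,\qquad\text{so that}\quad-2\langle T,e_i\rangle=1 .$$
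Replace $F(x,t)$ by $F(x+t\xi,t)-tT$. This pulls $\omega_t$ back by automorphisms, and makes the $a_i$ constant. Then $\langle\dot F,e_i\rangle$ vanishes on $D_i$. So $\Gamma(\dot F)$ is smooth and the Aeppli class is constant. With $\mathcal L=\partial_t-\Box-\partial_\xi$, we have
$$\mathcal LF=-T,\qquad\mathcal L\mu_i=-1 .$$
Below, constants $C$ are independent of $t\in[0,t_*)$.

### Step 1. The tangent planes

The tangent planes of $F$ are positive definite, and the normal spaces are negative definite. For $v\in E$, define a positive definite norm by
$$|v|_F^2=\langle v^\top,v^\top\rangle-\langle v^\perp,v^\perp\rangle=2|\nabla\langle F,v\rangle|^2-\langle v,v\rangle .$$
In particular $|\nabla\mu_i|^2=2|e_i|_F^2$. We claim that
$$\mathcal L\log|v|_F^2\le0\qquad(v\ne0).\tag{8}$$

After reparametrization, $F+tT$ moves by its mean curvature vector $\mathbf H$, and $\mathcal L$ becomes $\partial_t-\Delta_h$. Let $\mathrm{II}$ be the second fundamental form, and use the positive norm on normal vectors. The Gauss equation and $\partial_th=-2\langle\mathbf H,\mathrm{II}\rangle$ give $(\partial_th+2\operatorname{Ric})(Y,Y)=2|\mathrm{II}(Y,\cdot)|^2$. For $Q=|v|_F^2$, Bochner's formula and direct differentiation then give
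$$\mathcal LQ=-4|\langle\mathrm{II},v^\perp\rangle|^2-4|\mathrm{II}(v^\top,\cdot)|^2,\qquad dQ=4\langle\mathrm{II}(v^\top,\cdot),v^\perp\rangle .$$
Estimating $dQ$ in two ways and averaging,
$$|\nabla Q|\le2|v^\top|\,|\langle\mathrm{II},v^\perp\rangle|+2|v^\perp|\,|\mathrm{II}(v^\top,\cdot)|.$$
By Cauchy–Schwarz, $|\nabla Q|^2\le-Q\,\mathcal LQ$. This is (8).

Next, $E_0=\operatorname{span}(e_i)$ is nondegenerate. Indeed, let $v\in E_0\cap E_0^\perp$, and choose a maximal cone $\sigma$ containing $x(v)$. The $e_i$ with $i\in\sigma$ span a maximal isotropic subspace. So $v=\sum_\sigma t_ie_i$, and $t_i\ge0$. Then $0=-2\langle T,v\rangle=\sum t_i$, and $v=0$.

For $v\in E_0^\perp$, both $\langle F,v\rangle$ and $|v|_F^2$ are smooth on $M$. They satisfy $\mathcal L\langle F,v\rangle=0$ and $\mathcal L|v|_F^2\le0$, so they are uniformly bounded. Put
$$W=\sum c_i\mu_i=\text{const}-2\langle F,T\rangle .$$
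Since $c_i>0$ and $\mu_i\geq0$, in any fixed norm on $E$ we obtain
$$\|F\|\le C(1+W).\tag{9}$$

### Step 2. A gradient estimate

Let $q_*$ be the least positive entry of $q$, and put $\Phi(\mu)=\kappa(e^{\mu/\kappa}-1)$. We claim that, for small $\kappa\in(0,q_*)$,
$$|\nabla\mu_i|^2\le\Phi(\mu_i).\tag{10}$$

On compact time intervals, (7) gives $|\nabla\mu_i|^2=\mu_i+O(\mu_i^2)$ near $D_i$. Also (4) gives $|\nabla\mu_i|^2=O(e^{\mu_i/q_*})$ everywhere. Together with Lemma 5(2), these show that (10) holds at $t=0$ if $\kappa$ is small.

They also show that $Z=|\nabla\mu_i|^2/\Phi(\mu_i)$ is continuous on $M\times[0,t_*)$. It equals $1$ on $D_i$, vanishes where $\mu_i=\infty$, and is smooth elsewhere. Since $(\log\Phi)''=-\Phi'/\Phi^2$, inequality (8) gives
$$\mathcal L\log Z\le(\Phi'/\Phi)(1-Z)$$
on $V$, and by continuity wherever $Z>1$. The maximum principle gives $Z\le1$.

Put $m_i=1-e^{-\mu_i/\kappa}\in[0,1]$. This function is $C^1$ in $s$ and positive off $D_i$. Near $D_i$, the quotient $m_i/s_i$ is smooth and positive. From (10),
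$$|\nabla m_i|^2\le m_i/\kappa,\qquad\mathcal Lm_i\le(2m_i-1)/\kappa .$$
Hence, on $V$,
$$\mathcal L\log(m_i+\varepsilon)\le\frac1\kappa\Big(2-\frac{\varepsilon}{(m_i+\varepsilon)^2}\Big)\qquad(\varepsilon\ge0).\tag{11}$$

### Step 3. Bounds away from the facets

Let $R_r=-\langle F+rT,F+rT\rangle$. On $M_\sigma$,
$$R_r=\sum_{i\in\sigma}y_i(\mu_i+r-a_i)+\text{smooth}.$$
Fix $r>\max a_i$. At each time $R_r$ attains its minimum on $V$. At that point $F+rT$ is normal, so $R_r\ge0$ everywhere. Thus $R_{r+1}=R_r+W+\text{const}\ge W-C$.

Consider
$$\Theta=R_{r+1}+\sum_i(r+1-a_i)\log m_i .$$
On $M_\sigma$ it equals $\sum_\sigma\mu_i\log(1/s_i)$ plus a $C^1$ function of $s$. So it is continuous on $M$. Its inward $s_i$-derivative along $D_i$ is $+\infty$, so its spatial maximum lies in $V$.

We have $\mathcal LR_{r+1}=-W+\text{const}$, and (11) gives $\mathcal L\Theta\le C-W$. At a space-time maximum with $t>0$ we therefore have $W\le C$. By (9), $\Theta\le R_{r+1}\le C$ there. Hence $\Theta\le C$ everywhere, and
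$$W\le C-C\sum\log m_i .$$
By Step 1 and (10), $F$ and each $|v|_F$ are bounded on every set
$$\Omega_\varepsilon=\{(x,t):m_i\ge\varepsilon\text{ for all }i\},\qquad\varepsilon>0 .$$

### Step 4. Bounds up to the divisors

We use the following principle.

*Let $\Psi$ be smooth on $V\times[0,t_*)$, with $\mathcal L\Psi\le C$. Suppose it is bounded above on each $\Omega_\varepsilon$, and on $V\times[0,t_1]$ for each $t_1<t_*$. Then $\Psi$ is bounded above.*

To see this, take $0<\delta\le1$ and consider
$$\Psi+\sum\log(m_i+\varepsilon)+\delta\sum\log m_i .$$
It attains its maximum on $V\times[0,t_1]$. Outside $\Omega_\varepsilon$, its image under $\mathcal L$ is at most $C+\kappa^{-1}(4d-1/(4\varepsilon))$, by (11). Fix $\varepsilon$ making this negative. The maximum then lies in $\Omega_\varepsilon$ or at $t=0$, so it is bounded independently of $\delta$ and $t_1$. Let $\delta\to0$.

Fix a maximal cone $\sigma$. Let $v$ run over a basis of $\{e_i:i\in\sigma\}^\perp$, and let $i\in\sigma$. Consider the functions
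$$\pm\langle F,v\rangle,\quad\log|v|_F^2,\quad-y_i,\quad y_i+\log m_i,\quad\log|\nabla y_i|^2-y_i.\tag{12}$$
Note that $y_i=\langle F,v_i\rangle$ for a null vector $v_i\in V^*$, so $2|\nabla y_i|^2=|v_i|_F^2$.

After adding $A\sum_{j\notin\sigma}\log m_j$, with $A$ large, each function in (12) satisfies the hypotheses of the principle. The bound on $\mathcal L$ follows from (8) and (11), and the bound on $\Omega_\varepsilon$ from Step 3. For the last hypothesis, work on $\{s'\le1\}$ in any chart $\sigma'$, with $t\le t_1$. There $\log m_j=-y_j'+O(1)$ for $j\in\sigma'$, and for every nonzero $v'\in E$,
$$\langle F,v'\rangle=\sum_{j\in\sigma'}\langle e_j,v'\rangle y'_j+O(1),\qquad
\log|v'|_F^2\le\sum_{j\in\sigma',\,\langle e_j,v'\rangle\ne0}y_j'+O(1).$$
So the functions (12) are at most $A\sum_{j\in\sigma'\setminus\sigma}y'_j+O(1)$, with $A$ independent of $t_1$.

Next, Cauchy–Schwarz and (10) give
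$$q_{ij}^2\le4|e_i|_F^2|e_j|_F^2\le\Phi(\mu_i)\Phi(\mu_j).$$
Combine this with Lemma 5(3). There is $\delta_0>0$ such that, at every $(x,t)$, the set $\{j:m_j<\delta_0\}$ lies in some maximal cone $\sigma$. For that $\sigma$, the functions (12) are uniformly bounded above at $(x,t)$.

At this point, therefore, $F-\sum_\sigma y_ie_i$ and its gradient are bounded. In particular $\mu_i\leq C$ for $i\in\sigma$. Using $\Phi(\mu_i)=\kappa m_ie^{\mu_i/\kappa}$, we get
$$s_i\le C,\quad m_i\le Cs_i,\quad s_i|\nabla y_i|^2\le C,\quad h(\nu_i,\nu_i)\le|\nabla\mu_i|^2\le Cs_i .$$
These inequalities bound the transverse metric and its inverse in the coordinates $z$. The form $\vartheta-dw_\sigma=\partial(f-B_\sigma x)$ is also bounded. Since the point lies in a fixed compact subset of $M_\sigma$, we conclude that on all of $M$,
$$C^{-1}\omega_0\le\omega_t\le C\omega_0,\qquad\|F_t-F_0\|_{C^1(M)}\le C,\qquad m_i(t)\le Cm_i(0).\tag{13}$$

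### Step 5. Higher regularity

We use the local estimate of Jordan and Streets [JS, main theorem]. Suppose that, on a coordinate ball and a time interval of length at most one,
$$\partial_t\omega=-\rho^{1,1},\qquad\partial_t\beta=-\rho^{2,0}.$$
Here $\beta$ is a torsion potential: a $(2,0)$-form with $\partial\omega+\bar\partial\beta=0$, in our sign convention. If $\omega$ is uniformly equivalent to a fixed metric and $\beta$ is bounded, then all derivatives of $\omega$ satisfy interior estimates depending only on these bounds.

In $\sigma$-coordinates, with $u_j=-\mu_j$, we have $\omega=\mathrm i\sum dw^\alpha\wedge d\bar w^\alpha+\mathcal D\psi$ for the smooth form
$$\psi=\tfrac12\big(u_j+\mathrm i\operatorname{Im}(\partial_jf\cdot\bar f)\big)d\zeta^j+\bar f\cdot dw .$$
Thus $\beta=-\mathrm i\partial\psi$ is a torsion potential. By (3), $\partial\dot\psi=\partial\Gamma(\dot F)$. So (6) gives $\partial_t\beta=-\rho^{2,0}$ along the unnormalized flow. Explicitly,
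$$\partial\psi=-\tfrac12\sum_j\partial\mu_j\wedge d\zeta^j+\sum_\alpha\partial\bar f^\alpha\wedge\big(dw^\alpha+\tfrac12\partial f^\alpha\big).$$
On compact subsets of $M_\sigma$, (10) and (13) give $|\partial\mu_j|^2\le Cs_j$, $|d\zeta^j|^2\le C/s_j$ and $|\partial f|\le C$. So $\beta$ is bounded there.

Undoing the normalization over a time interval of length at most one translates $x$ by a bounded amount. The estimate of [JS] therefore applies uniformly. Hence $t_*=\infty$, and $\omega_t$ is bounded in every $C^k(M)$.

### Step 6. The limit

Let $d\mathfrak v=e^{\langle F,T\rangle}\sqrt{\det h}\,dx$. By (13), this measure is uniformly comparable to $\prod_\sigma ds_i$ on each set $\{s\le1\}$. Its total mass is therefore bounded.

Write $\dot F=(\mathbf H-T^\perp)+Y$, with $Y$ tangent. The first variation formula is
$$\partial_t\,d\mathfrak v=\big(|\mathbf H-T^\perp|^2+\operatorname{div}_{\mathfrak v}Y\big)\,d\mathfrak v .$$
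On compact time intervals $|Y|$ is bounded, being the norm of the smooth form $\langle\dot F,\partial_jF\rangle d\zeta^j$. Also $|\nabla x|\le C\sum s_i^{-1/2}$ is integrable. Integrating against cutoffs $\chi(x/R)$ and letting $R\to\infty$ removes the divergence term. Thus
$$\int_0^\infty\!\!\int_V|\mathbf H-T^\perp|^2\,d\mathfrak v\,dt<\infty .$$

Choose $t_k\to\infty$ along which the inner integral tends to zero and $\omega_{t_k}$ converges smoothly to a metric $\omega_\infty$. The limit lies in the same Aeppli class, because Aeppli cohomology is finite-dimensional and so the image of $\mathcal D$ is closed.

By (1), the second derivatives of $F$ are linear combinations of first derivatives of $g$. After passing to a subsequence, $F_{t_k}$ therefore converges in $C^\infty_{\rm loc}(V)$ to a map $F$ with $\omega_\infty=\omega_F$ and $\mathbf H=T^\perp$. The vector $\Box F+\partial_\xi F-T$ is then tangent and has $x=0$. So it vanishes:
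$$\Box F=T-\partial_\xi F .$$
The right side is the velocity of $F(x-t\xi)+tT$ at $t=0$. By (3) and (6), $\rho^{1,1}=L_X\omega_\infty$ for a translation field $X$ with $X(x)=\xi$.

If $\xi=0$, write $T=(0,T_u,T_f)$. By (3), $\gamma=\Gamma(T)$ is a constant form plus $\mathrm i\,\partial\operatorname{Im}(f\cdot\bar T_f)$. Hence $\gamma-\bar\gamma$ is closed and $\rho=0$. This proves Theorem 2. ∎

## 5. Constructing pluriclosed metrics

**Proposition 7.** *Let $e_i=(\nu_i,b_i,p_i)$ satisfy* (a). *Assume that $q_{ij}\ne0$ whenever $\tau\cup\{i\}$ and $\tau\cup\{j\}$ are adjacent maximal cones. Then these vectors arise from an invariant pluriclosed metric on $M$.*

*Proof.* Let $F^{\rm PL}$ be linear on each cone, with $F^{\rm PL}(\nu_i)=e_i$. Let $F_R$ be its convolution with a radial mollifier that is positive exactly on the open ball of radius $R$.

On the star of a cone $I\subset\sigma$, the map $F^{\rm PL}-\sum_Iy_ie_i$ is independent of the $y_i$ with $i\in I$. Also $\langle F^{\rm PL},e_i\rangle=0$ there for $i\in I$. Near the open stratum of $I$, the convolution only involves this star. Hence $F_R$ is admissible.

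By (a), $h_{F_R}(v,v)$ is the variance of $B_\sigma v$, when each maximal cone $\sigma$ is weighted by its mass under the translated mollifier. So $h_{F_R}\ge0$.

For adjacent cones $\sigma=\tau\cup\{i\}$ and $\sigma'=\tau\cup\{j\}$, choose $t>0$ and $t_k$ so that $te_i+e_j-\sum_\tau t_ke_k$ has $x=0$. Its square is $-tq_{ij}\neq0$, so its $f$-component is nonzero. Therefore the kernel of $B_\sigma-B_{\sigma'}$ on $V$ is exactly the span of $\tau$.

Over a compact subset of the open stratum of $I$, all maximal cones containing $I$ have positive weight once $R$ is large. The variance then vanishes only for $v$ in the span of $I$. In other words, $h_{F_R}$ is positive there in the directions along the stratum.

Let $S_k$ be the union of the strata of $M/G$ of dimension at most $k$. We construct, by induction on $k$, an admissible $F$ whose transverse form $h_F$ is positive at all points of $S_k$. For $S_{-1}=\emptyset$, take any $F_R$.

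Suppose $h_F$ is positive on $S_{k-1}$, hence on an open neighbourhood $O$ of it. The form $h_F$ is concave in $(u,f)$. So the admissible map $F'=(1-\varepsilon)F_R+\varepsilon F$ satisfies
$$h_{F'}\ge(1-\varepsilon)h_{F_R}+\varepsilon h_F .$$
Take $R$ large and then $\varepsilon>0$ small. Then $h_{F'}$ is positive on $O$, and positive along the strata on the compact set $S_k\setminus O$.

For each $k$-dimensional open stratum, with cone $I\subset\sigma$, choose a cutoff $\chi\geq0$ on $M_\sigma/G$. Take it equal to $1$ on the part of that stratum outside $O$, with compact support meeting no other stratum of $S_k$. In $\sigma$-coordinates, subtract $A\chi s_i$ from $u_i$ for each $i\in I$. This preserves admissibility. On $S_k$, it only adds $A\chi$ to the coefficients of $\mathrm i\,dz_i\wedge d\bar z_i$ for $i\in I$. For large $A$, the resulting form is positive on $S_k$. The case $k=n$ proves the proposition. ∎

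## 6. Proof of Theorem 1

Take $n=2$ and $d\ge5$, with indices $j\in\mathbb Z/d$ and maximal cones $\{j,j+1\}$. Fix an integer $m$ with $0\le m\le d-3$. We take the $p_j$ in a real subspace $\mathbb R^{1+m}\subset\mathbb C^\ell$, with Euclidean product $(\cdot,\cdot)$. Put $A_j=\det(\nu_j,\nu_{j+1})$.

### Condition (a) as one equation

Condition (a) says that, for some numbers $t_j$,
$$b_j(\nu_j)=|p_j|^2,\quad b_j(\nu_{j+1})=(p_j,p_{j+1})+t_jA_j,\quad b_{j+1}(\nu_j)=(p_j,p_{j+1})-t_jA_j.\tag{14}$$
We have $A_j\nu_{j-1}+A_{j-1}\nu_{j+1}=\det(\nu_{j-1},\nu_{j+1})\nu_j$. So these equations are compatible exactly when $t_{j-1}-t_j=\mathcal E_j$, where
$$\mathcal E_j=\frac{(p_j,p_{j-1})}{A_{j-1}}+\frac{(p_j,p_{j+1})}{A_j}-\frac{\det(\nu_{j-1},\nu_{j+1})}{A_{j-1}A_j}|p_j|^2 .$$
Fix $t_0$, define $t_1,\dots,t_{d-1}$ recursively, and define $b_j$ by the first two equations of (14). Then the $b_j$ depend continuously on $(\nu,p)$, and (a) holds whenever $\mathcal E:=\sum\mathcal E_j$ vanishes.

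### A model configuration

Identify $V$ and $V^*$ with $\mathbb C$. Put $\theta=2\pi/d$, $R=2\cos(\theta/2)>1$ and $\varrho=\sqrt{R^2-1}$. Let $\alpha_j=\alpha+j\theta$ and $\beta_j=\alpha_j+\theta/2$, with $\alpha$ chosen so that $\cos3\beta_j\ne1$ for all $j$. Set
$$\nu_j^\circ=Re^{\mathrm i\alpha_j}+e^{-2\mathrm i\alpha_j},\qquad b_j^\circ=Re^{\mathrm i\alpha_j}-e^{-2\mathrm i\alpha_j},\qquad p_j^\circ=(\varrho,0).$$
Direct calculation gives
$$q_{jk}=4\big(1-\cos(j-k)\theta\big)\big(\cos\theta-\cos(j-k)\theta\big),$$
$$A_j=2\sin\theta\,(1-\cos3\beta_j)>0,\qquad\nu^\circ_{j+1}-\nu^\circ_j=-4\sin\theta\,\sin(3\beta_j/2)\,e^{-\mathrm i\beta_j/2}.$$
Thus (a) holds, and $q_{jk}>0$ for $k\ne j,j\pm1$. No two edges of the polygon $\nu^\circ$ are parallel.

In $\nu_j^\circ=e^{\mathrm i\alpha_j}(R+e^{-3\mathrm i\alpha_j})$, the second factor has positive real part. So the increments of argument can be chosen in $(\theta-\pi,\theta+\pi)$ with sum $2\pi$. Since $A_j>0$, they lie in $(0,\pi)$. Hence the $\nu_j^\circ$ generate a complete fan.

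The residues $0,\pm1,\pm2$ are distinct modulo $d$. So the vectors $(\nu_j^\circ,b_j^\circ)$ span $\mathbb R^4$ and sum to zero. Take $t_0$ from this model. For $(\nu,p)$ near $(\nu^\circ,p^\circ)$, project $(1,\dots,1)$ onto the space of linear relations among the $(\nu_j,b_j)$. This gives continuous functions $c_j(\nu,p)>0$ with
$$\sum c_j\nu_j=0,\qquad\sum c_jb_j=0.\tag{15}$$
All choices below are made in a neighbourhood of the model on which this holds, the fan is complete, and $q_{j-1,j+1}>0$.

### Choosing a lattice polygon

For $p=p^\circ$, the function $\mathcal E$ becomes
$$\mathcal E^\circ(\nu)=\varrho^2\sum_j\frac{K_j}{A_{j-1}A_j},\qquad K_j=\det(\nu_j-\nu_{j-1},\nu_{j+1}-\nu_j)\ne0 .$$
It vanishes at $\nu^\circ$. Replacing $\nu_0$ by $\nu_0/t$ gives derivative $2\varrho^2K_0/(A_{-1}A_0)\ne0$ at $t=1$. So $\mathcal E^\circ$ takes both signs arbitrarily near $\nu^\circ$.

Under translation of the polygon by $-v$, the $K_j$ are unchanged. Each $A_j$ becomes an affine function of $v$ that vanishes on the line of the $j$th edge. These lines are distinct. On the line $A_0=0$, the coefficient $K_0/A_{-1}+K_1/A_1$ of $1/A_0$ is not identically zero, since its two terms have poles at different points. So the rational function $v\mapsto\mathcal E^\circ(\nu^\circ-v)$ is not identically zero.

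Choose a small $v$ at which it is nonzero. Then there is a nonempty open set of polygons $P$ near $\nu^\circ$ with
$$\mathcal E^\circ(P)\,\mathcal E^\circ(P-v)<0.\tag{16}$$

We can choose such a $P$ to be an affine image of an integer polygon $(X_j,Y_j)$ with primitive edges. First choose rational abscissae, consecutive ones distinct. Rescale them to integers $X_j$ whose consecutive differences have greatest common divisor one. For each prime dividing some difference, the edges whose difference it divides form a union of paths. So we can prescribe the $Y_j$ modulo that prime with $Y_{j+1}\not\equiv Y_j$ on those edges. By the Chinese remainder theorem, these finitely many conditions are compatible. Finally take ordinates $Y_j/L$; for $L$ large, they can approximate any given values.

### Solving the equations

Let $\eta_1,\dots,\eta_m$ be the standard basis of $\mathbb Z^m$, and let the remaining $\eta_j$ be zero. For $(s,\delta)\in[0,1]\times[0,1]^m$, put
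$$\nu_j=P_j-sv,\qquad p_j=\big(\varrho,\ \varepsilon(\eta_j-\delta)\big).$$
For small $\varepsilon>0$, (16) shows that $\mathcal E$ has opposite signs on the faces $s=0$ and $s=1$. The $k$th component of $\sum c_j(\eta_j-\delta)$ is positive on $\delta_k=0$ and negative on $\delta_k=1$. By the Poincaré–Miranda theorem, these $1+m$ functions have a common zero.

At that zero, (a) holds, and (15) gives
$$\sum c_je_j=\Big(0,\,0,\,\big(\varrho\textstyle\sum c_j,\,0\big)\Big).$$
Thus $\sum_jq_{ij}c_j=2\varrho^2\sum_jc_j$ for every $i$. After rescaling $c$, condition (S) holds with $\sum c_j\nu_j=0$.

The integer vectors $(1,X_j,Y_j,\eta_j)$ span $\mathbb R^{3+m}$, because three consecutive, noncollinear vertices have $\eta_j=0$. The vectors $\lambda_j=2\pi\mathrm i(-\nu_j,p_j)$ are their images under an injective linear map. So the $\lambda_j$ generate a lattice $\Lambda_0$ of rank $3+m$. Since the edges are primitive, each pair $\lambda_j,\lambda_{j+1}$ is part of a basis of $\Lambda_0$.

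For odd $m$, take $\ell=(m+1)/2$ and $\Lambda=\Lambda_0$. For $m=0$, take $\ell=1$ and a lattice $\Lambda=\Lambda_0\oplus\mathbb Z$ in $\mathfrak g$. These data define a compact complex manifold $M$. By Proposition 7 and Theorem 2, it carries a BHE metric.

### The diffeomorphism types

The projection $X(\Delta)\to M$ is a homotopy equivalence with trivial vertical tangent bundle. Hence $\pi_1(M)=\Lambda/\Lambda_0$. There is a character taking the value $1$ on every $\lambda_j$. So $X(\Delta)$ has trivial canonical bundle, and $M$ is spin.

We use Oh's classification [O1, O2]. A closed simply connected spin 6-manifold with an effective $T^4$-action whose orbit space is a $d$-gon is diffeomorphic to $M_{d-4}$. The corresponding 5-manifold with an effective $T^3$-action is $Y_{d-3}$.

- If $m=1$, then $M\cong M_{d-4}$.
- If $m=0$, then $G=T^3\times S^1$, and $M/T^3$ is a principal circle bundle over the contractible space $M/G$. Trivializing it gives $M\cong S^1\times(M/S^1)\cong S^1\times Y_{d-3}$.
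- If $d=2N-2$ and $m=d-3$, the $\lambda_j$ form a basis of $\Lambda$. Then $M$ is the moment-angle manifold of the $d$-gon and has complex dimension $N$. It is 2-connected, because $X(\Delta)$ is the complement in $\mathbb C^d$ of subspaces of complex codimension two.

None of these manifolds has a degree-two class with nonzero top power, so none is Kähler. Letting $d$ vary proves Theorem 1. ∎

**An explicit example.** Take $d=6$ and
$$\nu_j=e^{\pi\mathrm ij/3},\qquad b_j=\tfrac43\nu_j,\qquad p_j=1+\mathrm i(-1)^j/\sqrt3,$$
with $\Lambda$ generated by the $\lambda_j$. Then $q_{jk}=0$ for $k=j,j\pm1$, and $q_{jk}=4$ otherwise. The numbers $c_j=1/12$ solve (S), and $\sum c_j\nu_j=0$. This gives a BHE metric on a simply connected principal elliptic bundle over the del Pezzo surface of degree six.

## References

[ALL] V. Apostolov, A. Lahdili, K.-H. Lee, *Pluriclosed 3-folds with vanishing Bismut Ricci form: general theory in the quasi-regular case*, arXiv:2601.04937.

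[ALLR] V. Apostolov, A. Lahdili, K.-H. Lee, F. Rochon, *A gluing construction of Z-extremal Kähler metrics and new examples of Bismut Hermitian-Einstein 3-folds*, arXiv:2609.25250.

[GI] P. Gauduchon, S. Ivanov, *Einstein–Hermitian surfaces and Hermitian Einstein–Weyl structures in dimension 4*, Math. Z. 226 (1997).

[GJS] M. Garcia-Fernandez, J. Jordan, J. Streets, *Non-Kähler Calabi–Yau geometry and pluriclosed flow*, arXiv:2106.13716.

[I1] H. Ishida, *Complex manifolds with maximal torus actions*, J. Reine Angew. Math. 751 (2019); arXiv:1302.0633.

[I2] H. Ishida, *Torus invariant transverse Kähler foliations*, Trans. Amer. Math. Soc. 369 (2017).

[JS] J. Jordan, J. Streets, *On a Calabi-type estimate for pluriclosed flow*, Adv. Math. 366 (2020); arXiv:1909.00808.

[LL] B. Lambert, J. D. Lotay, *Spacelike mean curvature flow*, arXiv:1808.01994.

[O1] H. S. Oh, *6-dimensional manifolds with effective $T^4$-actions*, Topology Appl. 13 (1982).

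[O2] H. S. Oh, *Toral actions on 5-manifolds*, Trans. Amer. Math. Soc. 278 (1983).

[S1] J. Streets, *Classification of solitons for pluriclosed flow on complex surfaces*, arXiv:1802.00170.

[S2] J. Streets, *Topology of low-dimensional generalized Ricci solitons and string backgrounds*, arXiv:2608.25829.

[ST] J. Streets, G. Tian, *A parabolic flow of pluriclosed metrics*, Int. Math. Res. Not. (2010).

[SU] J. Streets, Y. Ustinovskiy, *Classification of generalized Kähler–Ricci solitons on complex surfaces*, arXiv:1907.03819.

[WZ] X.-J. Wang, X. Zhu, *Kähler–Ricci solitons on toric manifolds with positive first Chern class*, Adv. Math. 188 (2004).
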